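\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
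\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title[The second Frobenius kernel]{The cohomology of the second Frobenius kernel of a simple algebraic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the cohomology of the second Frobenius kernel of any simple algebraic group in large characteristic, in every degree and as a representation of the group, by comparing it with an equivariant de Rham complex. The answer is given by the Koszul homology of the isospectral commuting variety.
\end{abstract}

\maketitle

\tableofcontents

\setlength{\parskip}{5pt}

\section{Intro.}

Let $G$ be a simple, simply connected algebraic group over an algebraically closed field $F$ of characteristic $p>0$. We write $G_{(r)}$ for its $r$-th Frobenius kernel, $M^{[r]}$ for the $r$-th Frobenius twist of a module $M$, and $\Delta(\lambda)$, $\nabla(\lambda)$ for the Weyl and induced modules of highest weight $\lambda$.

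Extensions between rational $G$-modules are studied one Frobenius kernel at a time. In rank one this can be carried through to the end. Parker found recursions for the extension groups between Weyl modules \cite{Pa}, and Miemietz and Turner obtained the whole Weyl extension algebra of $GL_2$ by applying one algebraic operator repeatedly, once for each power of $p$ \cite{MT}. For general $G$, the first step rests on the theorem of Friedlander--Parshall and Andersen--Jantzen that $H^\bullet(G_{(1)},F)$ is the coordinate ring of the nilpotent cone $\cN$ when $p$ exceeds the Coxeter number $h$ \cite{FP,AJ}. Our objective is the second step, the computation of
$$H^\bullet(G_{(2)},F).$$

The main earlier result in this direction is due to Suslin, Friedlander and Bendel, who described the spectrum of this ring in terms of infinitesimal one-parameter subgroups, which for large $p$ are commuting pairs of nilpotent elements \cite{SFB}. The cohomology groups themselves have been found for $SL_2$ \cite{AJ,Ng} and in low degrees \cite{FP2,BNP}, and Friedlander has studied the corresponding problem for the Heisenberg group \cite{Fr}. We know of no published computation in all degrees for a simple group of rank greater than one.

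Here we give one for every $G$, provided $p$ is large (Theorem \ref{main}). The answer is assembled from representations that are defined in characteristic zero, and $p$ enters only through the degrees in which they are placed. It follows that $H^m(G_{(2)},F)^{[-2]}$ has a good filtration, which is the case $r=2$, $\lambda=0$, $p$ large of Donkin's question about $H^m(G_{(r)},\nabla(\lambda))^{[-r]}$ (see \cite{Do} and \cite[II.12.15]{Ja}). We also obtain all the groups $\Ext^m_G(\Delta(\lambda)^{[2]},F)$. On the way we compute the cohomology of $G_{(1)}$ with coefficients in the polynomial functions on the Lie algebra (Theorem \ref{adjoint}); its vanishing in degree one is a theorem of Tange \cite{Ta}.

Our bound on $p$ is not explicit, because we reduce a theorem of Ginzburg \cite{Gi} modulo $p$. We determine the cohomology as a graded $G$-module and do not determine its product. The kernels $G_{(r)}$ with $r\geq 3$, and extensions between arbitrary untwisted Weyl modules, are not treated.

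\section{Geometric description of the cohomology.}\label{description}

Fix a Borel subgroup $B=TU$ whose roots are negative. Let $\g,\fb,\ft,\fu$ be the Lie algebras of $G,B,T,U$, and identify $\ft$ with $\fb/\fu$. Let $W$ be the Weyl group, $\ell=\dim\ft$ and $N=\dim\fu$. To say that $p$ is \emph{large} means that it exceeds a bound depending only on the root system; we always take $p>h$ and $p>N$. We write
$$J=F[\g]^G=F[\ft]^W,\qquad \cH=F[\ft]\otimes_JF=\bigoplus_{j=0}^N\cH^j$$
for the invariants and the coinvariant algebra.

Over $\bbC$, the \emph{isospectral commuting variety} is the closure in $\g\times\g\times\ft\times\ft$ of the set of points $(\Ad(g)x,\Ad(g)y,x,y)$ with $g\in G$ and $x,y\in\ft$. The group $G$ acts on the first two factors, and $W$ acts diagonally on the last two. Let $\cO$ be the coordinate ring of its normalisation, bigraded by degree in $x$ and in $y$. Let $\cR$ be the quotient of $\cO$ by the linear functions on the second copy of $\ft$, and put
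$$\cT_i=\bigoplus_{a,b\geq0}\cT_i^{a,b}=\Tor_i^{\bbC[\ft\times\ft]}(\cO,\bbC).$$
Each $\cT_i^{a,b}$ is a finite dimensional representation of $G\times W$.

For large $p$ these objects have well defined reductions modulo $p$, which we denote by the same letters (Proposition \ref{reduction}). Concretely,
\begin{equation}\label{flag}
\cT_i=R^{-i}\Ind_B^G\big(F[\fu\times\fu]\otimes\textstyle\bigwedge\fu^*\big),
\end{equation}
where the complex in brackets is the Koszul complex of the equations $[X,Y]=0$, placed in non-positive degrees. Our main theorem is the following.

\begin{thm}\label{main}
Suppose $p$ is large. For every $m$ there is an isomorphism of $G$-modules
$$H^m(G_{(2)},F)\cong\bigoplus_{2pa+2b-2j-i=m}\Hom_W\big(\cH^j,\cT_i^{a,b}\big)^{[2]},$$
where $a,b\geq0$, $0\leq i\leq\ell$ and $0\leq j\leq N$. Each module $\Hom_W(\cH^j,\cT_i^{a,b})$ has a good filtration, and has the same character as its counterpart over $\bbC$.
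\end{thm}

The terms with $a=0$ give back $F[\cN]$.

\begin{cor}
Suppose $p$ is large. For every dominant weight $\lambda$, the dimension of $\Ext^m_G(\Delta(\lambda)^{[2]},F)$ is the multiplicity of the simple module of highest weight $\lambda$ in the complex representation $\bigoplus_{2pa+2b-2j-i=m}\Hom_W(\cH^j,\cT_i^{a,b})$.
\end{cor}

\proof
The groups $\Ext^s_G(\Delta(\lambda),H^m(G_{(2)},F)^{[-2]})$ vanish for $s>0$, because the second argument has a good filtration. The Lyndon--Hochschild--Serre spectral sequence therefore collapses, and the group with $s=0$ counts the sections $\nabla(\lambda)$.
\endproof

We deduce Theorem \ref{main} from a description of the algebra
$$\bfa=H^\bullet(G_{(1)},F[\g]),$$
which has a cohomological and a polynomial grading. Identify $F[\ft]^{[1]}$ with the subring of $p$-th powers in $F[\ft]$, and put
$$\bfm=F[\ft]\otimes_{F[\ft]^{[1]}}\cR^{[1]},$$
with $W$ acting diagonally. If $f$ has degree $e$ and $r\in\cR^{a,b}$, we give $f\otimes r$ polynomial degree $e+pa$ and cohomological degree $2b$.

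\begin{thm}\label{adjoint}
Suppose $p$ is large. There is a $G$-equivariant isomorphism of $J$-modules from $\bfa$ to the sign-isotypic component $\bfm^{\sgn}$, which preserves the cohomological degree and raises the polynomial degree by $N$. The algebra $\bfa$ vanishes in odd cohomological degrees, and is a Cohen--Macaulay ring of dimension $\dim\g$.
\end{thm}

\section{Example.}

Let $G=SL_2$. Then $\fu$ is abelian, so the differential in \eqref{flag} is zero, and
$$\cT_0^{a,b}=\nabla(2a+2b)\quad(a,b\geq0),\qquad \cT_1^{a,b}=\nabla(2a+2b-2)\quad(a,b\geq1).$$
The module $\cT_0$ is generated over $F[\g\times\g]$ by $1$, so $W$ acts trivially on it. If $x$ and $y$ are the coordinates on the two copies of $\ft$, the relation $xY=yX$ holds in $\cO$. It provides Koszul cycles which generate $\cT_1$, and $W$ acts on these by the sign. Thus $\cT_0$ pairs with $\cH^0$ and $\cT_1$ with $\cH^1$. Theorem \ref{main} says that $H^\bullet(G_{(2)},F)^{[-2]}$ is the sum of the modules
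\begin{align*}
\nabla(2a+2b)&\quad\text{in degree }2pa+2b&&(a,b\geq0),\\
\nabla(2a+2b-2)&\quad\text{in degree }2pa+2b-3&&(a,b\geq1).
\end{align*}
This agrees with the classical calculation. There one induces from $B$ the $T_{(2)}$-invariants of $H^\bullet(U_{(2)},F)=F[x_1,x_2]\otimes\bigwedge(\lambda_0,\lambda_1)$, which are spanned by the monomials $x_1^{pa}x_2^b$ and $x_1^{pa-1}\lambda_1x_2^{b-1}$.

\section{Outline.}

Since the first Frobenius kernel has cohomology $F[\cN]$, we need to compute $H^\bullet(G_{(1)},F[\cN])$. This is obtained from $\bfa$ by killing the invariants of positive degree, so most of our work concerns $\bfa$.

In Section \ref{recollections} we recall Ginzburg's theorem and reduce it modulo $p$. In Section \ref{rigidity} we show that $\cR$ has no equivariant endomorphisms other than the obvious ones. In Section \ref{derham} we introduce the de Rham complex $\bbD$ of $\fb/B$ relative to $\ft/T$, and use the Cartier isomorphism to identify its cohomology with $\bfm$. The central observation, Proposition \ref{adjugate}, is that Cramer's rule provides a map from $\bfa$ into this cohomology. In Section \ref{algebra} we see that this map is split injective, and Section \ref{rigidity} identifies its image. Theorem \ref{main} is proved in Section \ref{second}. A splitting lemma for de Rham complexes is relegated to an appendix.

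The idea of studying the adjoint action through the family $G\times^B\fb\to\ft$ comes from the work of Hotta and Kashiwara on the Harish-Chandra system in characteristic zero \cite{HK}. The computation in Section \ref{rigidity} is modelled on the usual computation of the endomorphisms of a Springer sheaf by means of the Bruhat decomposition; see \cite{BCHN} for coherent Springer sheaves.

\section{Recollections on commuting varieties.}\label{recollections}

We use the following standard facts, valid for large $p$. The rings $F[\g]$ and $F[\ft]$ are free over $J$, we have $F[\cN]=F[\g]\otimes_JF$, and $F[\g]$ has a good filtration \cite{AJ}. Moreover
\begin{equation}\label{springer}
R\Ind_B^GF[\fb]=F[\g]\otimes_JF[\ft],\qquad R\Ind_B^GF[\fu]=F[\cN]
\end{equation}
(see \cite[3.4.1]{BMR} and \cite[II.12.12]{Ja}).

Let
$$\cK=F[\fb\times\fu]\otimes\textstyle\bigwedge\fu^*$$
be the dg algebra in which $\eta\in\fu^*\subset\bigwedge\fu^*$ has cohomological degree $-1$ and differential $\langle\eta,[X,Y]\rangle$, where $(X,Y)\in\fb\times\fu$. It is bigraded: linear functions of $X$, linear functions of $Y$, and the generators $\eta$ have bidegrees $(1,0)$, $(0,1)$ and $(1,1)$. The ring $F[\g\times\g]$ acts on $R\Ind_B^G\cK$, and so does $F[\ft]$, through the image of $X$ in $\ft$. Let $\cK^+$ be defined in the same way with $(X,Y)\in\fb\times\fb$.

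\begin{thm}[{Ginzburg \cite[\S1.3, \S1.6]{Gi}}]\label{ginzburg}
Over $\bbC$, the complex $R\Ind_B^G\cK^+$ has cohomology only in degree zero, where it is isomorphic to $\cO$, compatibly with $G$, the bigrading and the maps from $\bbC[\g\times\g\times\ft\times\ft]$. The ring $\cO$ is Cohen--Macaulay, of dimension $\dim\g+\ell$.
\end{thm}

\begin{prop}\label{reduction}
Suppose $p$ is large, and work over $F$.
\begin{enumerate}[(i)]
\item The complex $R\Ind_B^G\cK$ has cohomology only in degree zero. This cohomology $\cR$ is a Cohen--Macaulay $F[\g\times\g]$-module of dimension $\dim\g$.
\item The group $W$ acts on $\cR$. The action preserves the bigrading, commutes with $G$ and $F[\g\times\g]$, and is compatible with the action of $W$ on $F[\ft]$.
\item The modules $\cR$ and $\cT_i=\Tor_i^{F[\ft]}(\cR,F)$ have good filtrations. They have the same bigraded $G\times W$-characters as over $\bbC$, and \eqref{flag} holds.
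\end{enumerate}
\end{prop}

\proof
Work first over $\mathbb Q$, over which all the objects in Theorem \ref{ginzburg} and the action of $W$ are defined. The variety of commuting pairs $(X,Y)$ with $Y$ nilpotent is a finite union of conormal bundles to nilpotent orbits, so it has dimension $\dim\g$. The spectrum of $\cR$ is finite over it. Hence the $\ell$ linear functions defining $\cR$ form a regular sequence in $\cO$. The same functions form a regular sequence in $\cK^+$ with quotient $\cK$. This proves (i) and (ii) over $\mathbb Q$, and identifies $\Tor^{\mathbb Q[\ft]}(\cR,\mathbb Q)$ with $\Tor^{\mathbb Q[\ft\times\ft]}(\cO,\mathbb Q)$. In the same way, \eqref{flag} follows from (i) over any field.

The complex $\cK$ is defined and flat over $\mathbb Z$, and $G\times^B(\fb\times\fu)$ is proper over $\g\times\g$. So $R\Ind_B^G\cK$ has finitely generated cohomology over $\mathbb Z[\g\times\g]$, and commutes with derived base change. After inverting one integer we may assume that it is concentrated in degree zero, that $W$ preserves $\cR$, and that $\cR$ and the $\cT_i$ are flat over the base. Their formation then commutes with reduction modulo $p$.

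Over $\mathbb Q$ each of these finitely many modules has a finite equivariant graded resolution by modules $\mathbb Q[\g\times\g]\otimes E$, with $E$ a finite dimensional $G$-module. The resolution of $\cR$ can be chosen of length $\dim\g$. After inverting another integer these resolutions are defined and exact over the base, so they stay exact modulo $p$. This shows that $\cR$ is Cohen--Macaulay over $F$. For large $p$ the finitely many modules $E$ reduce to direct sums of simple induced modules, so every term of every resolution has a good filtration. The cokernel of an injection between modules with good filtrations has a good filtration \cite[II.4.17]{Ja}, and (iii) follows.
\endproof

From now on $p$ is large. By \eqref{springer}, the part of $\cR$ of degree zero in $Y$ is
$$\cR^{\bullet,0}=F[\g]\otimes_JF[\ft],$$
with $W$ acting through the second factor.

\section{Endomorphisms of $\cR$.}\label{rigidity}

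\begin{prop}\label{end}
Every $G$-equivariant $F[\g\times\g]$-linear endomorphism of $\cR$ is given by an element of the skew group ring $F[\ft]\rtimes W$. Such an endomorphism is zero if it vanishes on $\cR^{\bullet,0}$.
\end{prop}

\proof
The ring $F[\ft]\rtimes W$ acts faithfully on $\cR^{\bullet,0}$. It is therefore enough to bound the dimension of the space of endomorphisms, in each bidegree, by that of $|W|$ copies of $F[\ft]$.

Let $\cC=F[\g\times\g]\otimes\bigwedge\g^*$ be the Koszul complex of the equations $[X,Y]=0$ on $\g\times\g$. Each Borel subalgebra $\fb_1$ gives a copy $\cK(\fb_1)$ of $\cK$, which is a quotient dg algebra of $\cC$. These form a sheaf on the flag variety $\cB$, and $R\Gamma(\cB,\cK)$ is an equivariant dg $\cC$-module whose only cohomology is $\cR$. Since $\cC$ lies in non-positive degrees, our space of endomorphisms is
\begin{equation}\label{ext}
\Ext^0_{\cC,G}\big(R\Gamma(\cB,\cK),R\Gamma(\cB,\cK)\big),
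\end{equation}
computed in the derived category of equivariant dg $\cC$-modules.

\emph{Step 1: removing the differentials.} Filter $\cC$ and $\cK$ by exterior degree. The associated graded objects are $\cC$ and $\cK$ with zero differential. The diagonal bimodule of $\cC$ has a Tate resolution, obtained from $\cC\otimes\cC$ by adjoining exterior variables $\g^*\oplus\g^*$ in degree $-1$ and divided power variables $\g^*$ in degree $-2$. The identity
$$[X,Y]-[X',Y']=[X-X',Y]+[X',Y-Y']$$
gives it an equivariant differential. Give the new exterior variables filtration degree $0$, and the $j$-th divided powers filtration degree $j$. Using this resolution and a bounded model for $R\Gamma(\cB,\cK)$, we obtain a filtered complex computing the $\Ext$ groups, and the filtration is finite in each cohomological degree. The associated graded complex computes the same $\Ext$ groups with the differentials of $\cC$ and $\cK$ set to zero. As we only want an upper bound for \eqref{ext}, we assume from now on that these differentials are zero.

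\emph{Step 2: passing to $\cB\times\cB$.} Now $\cC$ is the free graded commutative algebra on three copies of $\g^*$, two even and one odd. The algebra $\cK(\fb_1)$ is its quotient by a subspace of the generators, and so has a Koszul resolution $\mathcal P(\fb_1)$ which depends equivariantly on $\fb_1$. By Serre duality on the first factor, \eqref{ext} is the $G$-equivariant hypercohomology in degree zero of the complex
$$(\omega_\cB\boxtimes\mathcal O_{\cB})[N]\otimes\Hom_\cC\big(\mathcal P(\fb_1),\cK(\fb_2)\big)$$
on $\cB\times\cB$. In each bidegree this is a bounded below complex of vector bundles. It suffices to show that its equivariant cohomology with supports in any one of the $|W|$ orbits is bounded, in degree zero, by $F[\ft]$.

\emph{Step 3: one orbit.} Choose a point $(\fb_1,\fb_2)$ of the orbit with $\ft\subset\fb_1\cap\fb_2$. Its stabiliser is $T\ltimes(U_1\cap U_2)$, where $U_i$ is the unipotent radical belonging to $\fb_i$. Divide the roots into the sets $\Phi_{12}$, $\Phi_1$, $\Phi_2$, $\Phi_0$ of those occurring in both $\fb_1$ and $\fb_2$, only in $\fb_1$, only in $\fb_2$, and in neither. Then $\Phi_0=-\Phi_{12}$. Write $\Sigma$ for the monoid generated by $\Phi_0$, and $\gamma_0$, $\gamma_2$ for the sums of the roots in $\Phi_0$, $\Phi_2$.

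As a $T$-module, $\Ext_\cC(\cK(\fb_1),\cK(\fb_2))$ is a tensor product with one factor for each root space and one for $\ft$. The factors are as follows.
\begin{itemize}
\item A root $\beta\in\Phi_{12}$ gives the functions in two even variables and one odd variable, all of weight $-\beta\in\Phi_0$.
\item A root in $\Phi_1$ gives $F$.
\item A root $\beta\in\Phi_2$ gives a line. The two even variables each contribute weight $\beta$ and degree $1$, and the odd one contributes weight $-\beta$ and degree $-1$. So the line has weight $\beta$, degree $1$ and bidegree $(0,0)$.
\item A root $\beta\in\Phi_0$ gives two exterior generators and one polynomial generator, all of weight $\beta$.
\item The subalgebra $\ft$ gives $F[\ft]\otimes\bigwedge\ft\otimes S(\ft)$, with the last two factors generated in degrees $1$ and $2$.
\end{itemize}
The twist by $\omega_\cB[N]$ contributes weight $-\gamma_0-\gamma_2$ and degree $-N$. The normal space to the orbit is $\mathfrak n=\g/(\fb_1+\fb_2)$, whose weights are $\Phi_0$. Taking local cohomology along the orbit replaces a vector bundle by a filtered sheaf with sections its restriction tensored with $\det\mathfrak n\otimes(S^j\mathfrak n^*)^*$, $j\geq0$. This contributes weights in $\gamma_0+\Sigma$ and degree $|\Phi_0|$.

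The weights $\gamma_2$, $-\gamma_0-\gamma_2$, $\gamma_0$ add up to zero, and so do the degrees $|\Phi_2|$, $-N$, $|\Phi_0|$. Hence all the weights of the resulting coefficient modules lie in $\Sigma$, and the total part of weight zero is $F[\ft]\otimes\bigwedge\ft\otimes S(\ft)$.

The augmentation ideal of $F[U_1\cap U_2]$ has its weights in $\Sigma\setminus\{0\}$. The Hochschild complex then shows that, for a module with weights in $\Sigma$, the cohomology of $T\ltimes(U_1\cap U_2)$ is the zero weight space, placed in degree zero. So in cohomological degree zero the orbit contributes $F[\ft]$, as required.
\endproof

\section{An equivariant de Rham complex.}\label{derham}

\subsection{Definitions.}
For $n\geq0$, let $B$ act on $B^{n+1}\times\fb$ by
$$g\cdot(b_0,\dots,b_n,X)=(b_0g^{-1},\dots,b_ng^{-1},\Ad(g)X),$$
and put
$$Z_n=(B^{n+1}\times\fb)/B,\qquad S_n=(T^{n+1}/T)\times\ft.$$
Omitting and repeating the $b_j$ makes $Z_\bullet\to S_\bullet$ a map of simplicial affine schemes, and $F[Z_n]$ is a polynomial ring in $(n+1)N$ variables over $F[S_n]$. A $B$-module $M$ defines a vector bundle on each $Z_n$. The sections of these bundles form the Hochschild complex $C^\bullet(B,F[\fb]\otimes M)$.

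Let $\Omega_n^\bullet$ be the de Rham complex of $Z_n$ relative to $S_n$. There is an exact sequence of vector bundles on $Z_n$,
\begin{equation}\label{basic}
0\to\Omega^1_n\to\widehat\Omega^1_n\to\fu^*\to0,\qquad \widehat\Omega^1_n=(\fu^*)^{\oplus(n+1)}\oplus\fu^*.
\end{equation}
Here $\widehat\Omega_n^1$ consists of the forms on $B^{n+1}\times\fb$ relative to $T^{n+1}\times\ft$. Its first summand is trivial, and is spanned by the right invariant forms $\omega_j$ on the factors of $B^{n+1}$. Its second summand is the bundle attached to the $B$-module $\fu^*$, and consists of the forms $\langle\eta,dX\rangle$. The last map in \eqref{basic} is contraction with the vector fields of the action of $U$. It sends $\omega_j$ to $Y\mapsto-\langle\omega_j,\Ad(b_j)Y\rangle$, and $\langle\eta,dX\rangle$ to $Y\mapsto\langle\eta,[Y,X]\rangle$.

We also need the complex of forms in the direction of the group,
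$$\Theta^\bullet_n=\big(\Omega^\bullet_{B^{n+1}/T^{n+1}}\otimes F[\fb]\big)^B=F[Z_n]\otimes\textstyle\bigwedge^\bullet\big((\fu^*)^{\oplus(n+1)}\big).$$
Setting $dX=0$ gives a map of cosimplicial dg algebras $\rho:\Omega\to\Theta$.

Let $V=F[G]$, with $B$ acting by right translation. The vector bundle attached to $V^{[1]}$ is a Frobenius pullback, so we can use it as coefficients in both complexes. We define dg algebras
$$\bbD=\Tot\big(\Omega^\bullet_\bullet\otimes V^{[1]}\big),\qquad \bbD'=\Tot\big(\Theta^\bullet_\bullet\otimes V^{[1]}\big).$$
The group $G$ acts on them by left translation on $V$. They are complexes of $F[\ft]$-modules, and have a polynomial grading in which $X$ and $dX$ have degree one.

\subsection{Cohomology of differential forms.}
The second part of the next lemma is a relative version of \cite[\S2]{To}, which goes back to a theorem of Bott.

\begin{lem}\label{bott}
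\begin{enumerate}[(i)]
\item Projection onto forms of degree zero is a quasi-isomorphism $\bbD'\to C^\bullet(B,F[\fb]\otimes V^{[1]})$.
\item Let $\mathcal M$ be a cosimplicial $F[Z_\bullet]$-module, and $b\geq0$. There is a natural zigzag of quasi-isomorphisms between the total complexes of $\Omega^b_\bullet\otimes\mathcal M$ and $\cK^{\bullet,b}[-b]\otimes\mathcal M$. These zigzags are compatible with products.
\end{enumerate}
\end{lem}

\proof
The cosimplicial vector space $n\mapsto(\fu^*)^{\oplus(n+1)}$ has normalised complex $\fu^*\xrightarrow{\sim}\fu^*$, so it is cosimplicially homotopy equivalent to zero. The same is then true of its $j$-th exterior power for $j>0$, and of the tensor product of this with any cosimplicial vector space. This proves (i).

The sequence \eqref{basic} splits for each $n$, and gives a Koszul resolution
$$\Omega^b_n\to\textstyle\bigwedge^b\widehat\Omega^1_n\to\bigwedge^{b-1}\widehat\Omega^1_n\otimes\fu^*\to\dots\to S^b\fu^*.$$
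The elements that involve no $\omega_j$ form a subcomplex, isomorphic to $\cK^{\bullet,b}[-b]$. Filter the quotient by the number of $\omega_j$ that occur. After tensoring with $\mathcal M$ every section is acyclic in the cosimplicial direction, by the first paragraph. Summed over $b$, the two inclusions into the Koszul resolution are maps of algebras. This proves (ii).
\endproof

\subsection{The cohomology of $\bbD$.}

\begin{prop}\label{cartier}
\begin{enumerate}[(i)]
\item There is a $G$-equivariant isomorphism of bigraded $F[\ft]$-algebras $H^\bullet(\bbD)\cong\bfm$.
\item For every $m$, the truncation $\tau_{[m,m+\ell]}\bbD$ is isomorphic to the direct sum of its shifted cohomology modules, in the derived category of graded $G$-equivariant $F[\ft]$-modules.
\end{enumerate}
\end{prop}

\proof
By the Cartier isomorphism \cite[1.2]{DI}, which is natural and multiplicative, the $b$-th cohomology of $\Omega^\bullet_n\otimes V^{[1]}$ is
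$$F[S_n]\otimes_{F[S_n]^{[1]}}(\Omega^b_n\otimes V)^{[1]}.$$
Apply the Frobenius twist of Lemma \ref{bott}(ii), with $\mathcal M$ the base change of $C^\bullet(B,F[\fb]\otimes V)^{[1]}$ along $F[S_\bullet]^{[1]}\to F[S_\bullet]$. It identifies the cohomology of this cosimplicial module with that of the group $B^{[1]}\times_{T^{[1]}}T$, with coefficients in
$$F[\ft]\otimes_{F[\ft]^{[1]}}\big(\cK^{\bullet,b}[-b]\otimes V\big)^{[1]}.$$
This group is an extension of $B^{[1]}$ by $T_{(1)}$, which is diagonalisable and acts trivially on the coefficients. Also $R\Gamma(B,-\otimes V)=R\Ind_B^G$. By Proposition \ref{reduction}(i), the cohomology is therefore concentrated in cosimplicial degree $b$, where it equals $F[\ft]\otimes_{F[\ft]^{[1]}}(\cR^{\bullet,b})^{[1]}$.

So the multiplicative spectral sequence of the double complex is concentrated on the diagonal, and (i) follows. We also see that truncating $\Omega^\bullet_\bullet$ to the interval $[c,c+p-2]$ has the effect of truncating $\bbD$ to $[2c,2c+2p-4]$. By Lemma \ref{window} of the appendix, this truncation is the direct sum of its shifted cohomology modules. Since $\bbD$ has no odd cohomology and $2p-4\geq\ell$, this gives (ii).
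\endproof

We identify $H^\bullet(\bbD)$ with $\bfm$ from now on.

\begin{remark}\label{point}
The same construction and proof apply with $\fb$ and $\ft$ replaced by a point, and $\cK$ by $F[\fu]$. By \eqref{springer} we obtain a dg algebra $\bbD_0$ with cohomology $F[\cN]^{[1]}$. The map $\bbD_0\to\bbD$ induces the map $F[\cN]^{[1]}\to\bfm$ given by the functions of $Y$.
\end{remark}

\subsection{The adjugate map.}
Let $\delta\in F[\ft]$ be the product of the positive roots. It has degree $N$, and $F[\ft]^{\sgn}=\delta J$.

\begin{prop}\label{adjugate}
There is a map of cosimplicial complexes $\sigma:\Theta\to\Omega$ such that
$$\rho\sigma=\delta,\qquad\sigma\rho=\delta,\qquad\sigma(\rho(\omega)\theta)=\omega\,\sigma(\theta)$$
for all $\omega\in\Omega$ and $\theta\in\Theta$.
\end{prop}

\proof
The modules $\Omega^1_n$ and $\Theta^1_n$ are both free of rank $(n+1)N$ over $F[Z_n]$. In a section of $\Omega^1_n\subset\widehat\Omega^1_n$ we can choose the components $\omega_1,\dots,\omega_n,\eta$ freely, and \eqref{basic} then determines $\omega_0$. In these coordinates $\rho:\Omega^1_n\to\Theta^1_n$ is block triangular. One diagonal block is the identity, and the other is the transpose of $\ad X\circ\Ad(b_0)^{-1}:\fu\to\fu$, up to sign. Since $\det(\ad X|_\fu)=\pm\delta(X)$, the determinant of $\rho$ on $\Omega_n^1$ is a unit times $\delta$.

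Thus $\rho$ becomes an isomorphism of cosimplicial dg algebras when $\delta$ is inverted. Put $\sigma=\delta\rho^{-1}$. Every minor of the inverse of a matrix is, up to sign, a complementary minor divided by the determinant. Hence $\sigma$ maps $\Theta^i_n$ into $\Omega^i_n$ for every $i$. Multiplication by $\delta$ commutes with the differentials and the cosimplicial maps, because $\delta$ is a function on the base $\ft$. So $\sigma$ commutes with them too, and the three identities are clear.
\endproof

The map $\sigma$ is linear over $F[Z_\bullet]$, so it extends to our coefficients. It gives a $G$-equivariant map $\bbD'\to\bbD$ of polynomial degree $N$, with the same three properties.

\section{The algebra $\bfa$.}\label{algebra}

Let $\bbA=C^\bullet(G,F[\g]\otimes V^{[1]})$. This is a complex of graded $G$-equivariant $J$-modules. Since $V^{[1]}=F[G/G_{(1)}]$, its cohomology is $\bfa$. By \eqref{springer} and the generalised tensor identity, restriction to $B$ is a quasi-isomorphism of dg algebras
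$$\bbA\otimes_JF[\ft]\to C^\bullet(B,F[\fb]\otimes V^{[1]}).$$
With Lemma \ref{bott}(i), this identifies $\bbD'$ with $\bbA\otimes_JF[\ft]$ in the derived category.

Let $\epsilon\in FW$ be the idempotent of the sign representation, and let $\tr=\delta^{-1}\epsilon:F[\ft]\to J$. This is a $J$-linear map with $\tr(\delta)=1$. Consider the morphisms
\begin{equation}\label{retract}
\bbA\xrightarrow{\ \iota\ }\bbA\otimes_JF[\ft]\xrightarrow{\ \sigma\ }\bbD\xrightarrow{\ \rho\ }\bbA\otimes_JF[\ft]\xrightarrow{\ \tr\ }\bbA,
\end{equation}
where $\iota$ is the inclusion. Since $\rho\sigma=\delta$, their composite is the identity. We have proved:

\begin{lem}\label{summand}
In the derived category of graded $G$-equivariant $J$-modules, $\bbA$ is a direct summand of $\bbD$, up to a shift by $N$ in polynomial degree.
\end{lem}

\proof[Proof of Theorem \ref{adjoint}]
Pass to cohomology in \eqref{retract}. Then $\sigma\iota$ is an isomorphism from $\bfa$ onto the image of the idempotent
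$$e=\sigma\circ\iota\circ\tr\circ\rho:\bfm\to\bfm.$$
We claim that $e=\epsilon$.

The map $\rho:\bfm\to\bfa\otimes_JF[\ft]$ is a homomorphism of $F[\ft]$-algebras, induced by projection onto forms of degree zero. It sends the image of $F[\g\times\g]^{[1]}$ into the subalgebra $\bfa$. Indeed, the functions of $X$ go to the $p$-th powers in $F[\g]^{G_{(1)}}$. By Remark \ref{point} the functions of $Y$ come from $\bbD_0$, so they go into the image of $H^\bullet(B,V^{[1]})=H^\bullet(G_{(1)},F)$. Now $\iota$ and $\tr$ are $\bfa$-linear, and $\sigma$ is $\bfm$-linear by Proposition \ref{adjugate}. Hence $e$ is linear over $F[\g\times\g]^{[1]}$. It is also $G$-equivariant, and $\epsilon$ has both these properties.

Next consider the part $\bfm^0$ of cohomological degree zero. There $\rho$ is injective, being the inclusion of the closed $0$-forms among all $0$-forms. The algebra $\bfm^0$ is generated by $F[\ft]$ and $F[\g]^{[1]}$. So $\rho$ is $W$-equivariant on $\bfm^0$, if $W$ acts on $\bfa\otimes_JF[\ft]$ through the second factor. Therefore on $\bfm^0$ we have
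$$\rho e=\delta\,\iota\circ\tr\circ\rho=\epsilon\rho=\rho\epsilon,$$
and $e-\epsilon$ vanishes on $\bfm^0$.

As a $G$-equivariant $F[\g\times\g]^{[1]}$-module, $\bfm$ is a direct sum of $p^\ell$ copies of $\cR^{[1]}$, and $\bfm^0$ is the corresponding sum of copies of $(\cR^{\bullet,0})^{[1]}$. The matrix entries of $e-\epsilon$ are thus twists of equivariant endomorphisms of $\cR$ that vanish on $\cR^{\bullet,0}$. They are zero by Proposition \ref{end}. This proves the claim, and so $\bfa\cong\bfm^{\sgn}$.

In particular $\bfa$ lies in even degrees, and is commutative. It is a nonzero direct summand of $\bfm$ as an $F[\g\times\g]^{[1]}$-module. By Proposition \ref{reduction}(i), it is a Cohen--Macaulay ring of dimension $\dim\g$.
\endproof

\section{Passing from $\bfa$ to the second Frobenius kernel.}\label{second}

We write $F[\cN]_d$ for the functions of degree $d$ on the nilpotent cone.

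\begin{prop}\label{cone}
There are isomorphisms of $G$-modules
$$H^m(G_{(1)},F[\cN]_d)\cong\bigoplus_{\substack{pa-j=d\\ 2b-i=m}}\Hom_W\big(\cH^j,\cT_i^{a,b}\big)^{[1]}.$$
\end{prop}

\proof
Since $F[\g]$ is free over $J$, the complex $\bbA\otimes^L_JF$ computes $H^\bullet(G_{(1)},F[\cN])$. The $J$-module $F$ has projective dimension $\ell$, so the $m$-th cohomology of this complex depends only on $\tau_{[m,m+\ell]}\bbA$. A direct summand of a complex that splits into its shifted cohomology modules splits in the same way. Hence Lemma \ref{summand} and Proposition \ref{cartier}(ii) give
$$H^m(G_{(1)},F[\cN])\cong\bigoplus_i\Tor_i^J(\bfa^{m+i},F),$$
compatibly with $G$ and the polynomial grading.

By Theorem \ref{adjoint}, $\Tor^J(\bfa,F)$ is the sign component of $\Tor^J(\bfm,F)$, with polynomial degrees lowered by $N$. As $F[\ft]$ is free over both $J$ and $F[\ft]^{[1]}$, we have $G\times W$-equivariant isomorphisms
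$$\Tor_i^J(\bfm,F)\cong\Tor_i^{F[\ft]}(\bfm,\cH)\cong\Tor_i^{F[\ft]^{[1]}}(\cR^{[1]},\cH)\cong\cH\otimes\cT_i^{[1]}.$$
The last one holds because $p>N$, so that $p$-th powers of linear functions act as zero on $\cH$.

Multiplication gives a perfect pairing $\cH^{N-j}\otimes\cH^j\to\cH^N\cong\sgn$. So the sign component of $\cH^{N-j}\otimes(\cT_i^{a,b})^{[1]}$ is $\Hom_W(\cH^j,\cT_i^{a,b})^{[1]}$. It lies in polynomial degree $(N-j)+pa-N=pa-j$, and comes from $\bfa^{2b}$.
\endproof

Finally we use the formality and induction theorems of Achar and Riche \cite{AR}. For $p>h$ these provide a degrading functor from equivariant coherent sheaves on the Springer resolution to the derived category of $G$-modules. It sends the tensor product of the structure sheaf with a $G$-module $E$ to $E^{[1]}$, naturally in $E$. In view of \eqref{springer}, this yields isomorphisms
\begin{equation}\label{formal}
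H^m(G,E^{[1]})\cong\bigoplus_{d\geq0}H^{m-2d}(G,E\otimes F[\cN]_d)
\end{equation}
which are natural in the finite dimensional $G$-module $E$.

\proof[Proof of Theorem \ref{main}]
Both sides of \eqref{formal} commute with direct limits, so we may take $E=V^{[1]}$, with $G$ acting by right translation. Then $E^{[1]}=F[G/G_{(2)}]$, and we obtain
$$H^m(G_{(2)},F)\cong\bigoplus_{d\geq0}H^{m-2d}(G_{(1)},F[\cN]_d)^{[1]}.$$
By naturality this respects the action of $G$ by left translation. Proposition \ref{cone} now gives the required formula, with $m=2(pa-j)+2b-i$. Since $p$ does not divide $|W|$, each $\Hom_W(\cH^j,\cT_i^{a,b})$ is a direct summand of a sum of copies of $\cT_i^{a,b}$. The remaining assertions therefore follow from Proposition \ref{reduction}(iii).
\endproof

\section*{Appendix: Splitting truncated de Rham complexes.}

The lemma below is the theorem of Deligne and Illusie \cite{DI}, as refined by Achinger and Suh \cite{AS}. We need it in a form that is functorial enough to apply to a simplicial scheme, so we include a proof along their lines.

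Write $R=F[S_n]$ and $A=F[Z_n]$. Let $A'$ be the base change of $A$ along the Frobenius of $R$, and let $\varphi:A'\to A$ be the relative Frobenius. Then $\Omega^\bullet_n$ is a complex of $A'$-modules, and the Cartier isomorphism identifies its $i$-th cohomology with $\Omega^i_{A'/R}$.

\begin{lem}\label{window}
For every $c\geq0$ there is a zigzag of quasi-isomorphisms of graded complexes of $A'$-modules, compatible with the cosimplicial structure, between
$$\tau_{[c,c+p-2]}\Omega^\bullet_n\qquad\text{and}\qquad\bigoplus_{i=c}^{c+p-2}\Omega^i_{A'/R}[-i].$$
\end{lem}

\proof
Let $\tilde R$ and $\tilde A$ be the coordinate rings of $S_n$ and $Z_n$ over the Witt vectors of $F$. Lift the Frobenius to $\tilde R$ by raising the characters of the torus, and a fixed system of coordinates on $\ft$, to the $p$-th power. This lift is compatible with the cosimplicial maps. Base change along it gives a lift $\tilde A'$ of $A'$, which is a polynomial ring over $\tilde R$. Put
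$$P=\{(x,y)\in\tilde A\times\tilde A'\mid\bar x=\varphi(\bar y)\},\qquad E=\Omega^1_{P/\tilde R}\otimes_PA',$$
where a bar denotes reduction modulo $p$. The surjection $P\to\tilde A'$ has kernel $p\tilde A$, and has a section because $\tilde A'$ is a polynomial ring. Its conormal sequence is therefore split exact, and gives an exact sequence of finitely generated projective $A'$-modules
$$0\to A\xrightarrow{\ \kappa\ }E\to\Omega^1_{A'/R}\to0,\qquad\kappa(\bar x)=d(px,0).$$

If $(x,y)\in P$ then $dx$ is divisible by $p$. The assignment $(x,y)\mapsto\overline{dx/p}$ is a derivation, so it defines an $A'$-linear map $\zeta:E\to\Omega^1_n$. The values of $\zeta$ are closed forms, and $\zeta\kappa=d$. Moreover $\zeta$ sends $d(x^p,x\otimes1)$ to $\bar x^{p-1}d\bar x$, so it induces the inverse Cartier operator on $\Omega^1_{A'/R}$.

Let $K^{(i)}$ be the Koszul complex of $\kappa$,
$$\Gamma^iA\to\Gamma^{i-1}A\otimes E\to\dots\to\textstyle\bigwedge^iE,$$
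placed in degrees $0,\dots,i$. Here $\Gamma$ denotes divided powers, and all operations are taken over $A'$. The natural map $K^{(i)}\to\Omega^i_{A'/R}[-i]$ is a quasi-isomorphism. For $j<p$ we have maps
$$\Gamma^jA\otimes\textstyle\bigwedge^{i-j}E\to\Omega^{i-j}_n,\qquad x^{(j)}\otimes e_1\wedge\dots\wedge e_{i-j}\mapsto\dfrac{x^j}{j!}\,\zeta(e_1)\wedge\dots\wedge\zeta(e_{i-j}),$$
and these commute with the differentials.

If $c\leq i\leq c+p-2$, these maps are defined in all degrees $\geq c-1$, and in degree $i$ their values are closed. They therefore give a chain map $K^{(i)}\to\tau_{[c,c+p-2]}\Omega^\bullet_n$. On the $i$-th cohomology it induces the inverse Cartier isomorphism, so the sum over $i$ of these chain maps is a quasi-isomorphism. Every step of the construction respects the grading and the cosimplicial maps.
\endproof

The coefficients $V^{[1]}$ are obtained by tensoring over $A'$ with a flat cosimplicial $A'$-module. So the lemma also holds with these coefficients, equivariantly for the action of $G$ on $V$.

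\section*{Index of Notation}

\begin{tabular}{p{1.7cm}p{7cm}p{2.3cm}}
{\bf Symbol}&{\bf Explanation}&{\bf Location}\\
$J$, $\cH$&invariants and coinvariant algebra&Section \ref{description}\\
$\cO$&functions on the normalised isospectral variety&Section \ref{description}\\
$\cR$, $\cT_i$&a quotient of $\cO$, and its Koszul homology&Section \ref{description}\\
$\bfa$&$H^\bullet(G_{(1)},F[\g])$&Section \ref{description}\\
$\bfm$&$F[\ft]\otimes_{F[\ft]^{[1]}}\cR^{[1]}$&Section \ref{description}\\
$\cK$&Koszul complex on $\fb\times\fu$&Section \ref{recollections}\\
$\Omega$, $\Theta$&cosimplicial complexes of forms&Section \ref{derham}\\
$\bbD$, $\bbD'$&their total complexes with coefficients $V^{[1]}$&Section \ref{derham}\\
$\rho$, $\sigma$&restriction of forms, and its adjugate&Section \ref{derham}\\
$\bbA$&Hochschild complex computing $\bfa$&Section \ref{algebra}
\end{tabular}

\end{document}
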